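\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{unremarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\Em}[1]{\textbf{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

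\begin{document}

\begin{center}
{\large\bf Repulsion improves concentration:\\
nonlinear functionals of strong Rayleigh measures}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract:}
Pemantle and Peres showed that a Lipschitz function of a strong Rayleigh
measure is as concentrated as it would be under independence. Linear
statistics of these measures are often far more concentrated than that.
We show that the gain extends to nonlinear functionals. Place the sites
at arbitrary points of a Hilbert space, and let $f$ be Lipschitz-1 with
respect to moving a particle. Then $f$ obeys a Bernstein inequality whose
variance parameter is, up to a logarithm, the variance of the sum of the
positions. The same holds for determinantal point processes. For
instance, in a planar Coulomb gas of $N$ points at $\beta=2$, with any
background measure on the unit disc, every such $f$ has fluctuations
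$O(\sqrt{\log N})$, where the earlier bound is $O(\sqrt N)$. For sums of
local Lipschitz functions of any strong Rayleigh measure we prove more.
The moment generating function has no zeros in a disc of fixed radius,
and Bernstein and Berry--Esseen bounds hold with the exact variance.

\section{Introduction}

The purpose of this paper is to give concentration inequalities for
nonlinear functions of negatively dependent variables that become
stronger as the variables repel more strongly. The following special
case shows the size of the effect.

\begin{thm}\label{th:gas}
Let $\nu$ be a finite measure on the closed unit disc in $\C$ whose
support has at least $N$ points. Let $(z_1,\dots,z_N)$ have law
proportional to
$$\prod_{i<j}|z_i-z_j|^2\ \prod_{i}\nu(dz_i),$$
and let $f$ be a symmetric function on the $N$-th power of the disc that
is Lipschitz-1 in each variable. With $H_N:=\sum_{r\le N}1/r$, we have
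$\Var f\le 2H_N$ and
$$\P(f-\E f\ge a)\le\exp\left(-\frac{a^2}{4H_N+4a/3}\right).$$
\end{thm}

One may take $f$ to be the least cost of matching the particles to $N$
prescribed points, or the supremum of $\sum_i\psi(z_i)$ over any
uniformly bounded class of Lipschitz-1 functions $\psi$. For independent
points such a functional can fluctuate on the scale $\sqrt N$. No
regularity of $\nu$ is assumed. The general results are in
Section~\ref{sec:results}.

\subsection{Known inequalities}

Let $X=(X_1,\dots,X_n)$ be strong Rayleigh, put $\mu:=\E\sum_iX_i$, and
let $f$ be Lipschitz-1 for the Hamming distance. Pemantle and
Peres~\cite{PP} proved that
\begin{equation}\label{eq:PP}
\P(f-\E f>a)\le3\exp\left(-\frac{a^2}{16(a+2\mu)}\right),
\end{equation}
together with a version for determinantal point processes. Later work
weakened the dependence hypothesis~\cite{GV,CGM}, derived such bounds
from modified log-Sobolev inequalities~\cite{HS,CGM}, and allowed
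weighted Hamming distances and matrix values~\cite{AP,KS}. In these tail
bounds the variance parameter is of at least the order that independence
would give.

For linear statistics much more is known. Breuer and Duits~\cite{BD}
proved a Bernstein inequality with the true variance for determinantal
processes; see~\cite{BGST} for extensions. That variance can stay bounded
as the number of points grows, which is one reason determinantal
processes are used for sampling~\cite{BH}. Michelen and
Sahasrabudhe~\cite{MS} obtained sharp normal approximation for linear
statistics from zero-free regions; see also~\cite{DGTT}.

For nonlinear functionals, bounds that reflect repulsion have needed
additional structure. For log-gases on the line they follow from
convexity of the potential~\cite{CL}. For the Gaussian weight in the
plane, a recent Poincar\'e inequality of Chafa\"{\i}~\cite{Cha} gives a
variance bound with no logarithm. For more general confining potentials,
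the Coulomb transport inequalities of~\cite{CHM} control deviations on
the scale $\sqrt{N\log N}$ in the units of Theorem~\ref{th:gas}. For sums
of local terms, the normal approximation results
of~\cite{BYY,Fen,CXY} rest on decay of spatial correlations.

\subsection{Two refinements}

We refine~\eqref{eq:PP} in two ways, each valid for every strong Rayleigh
measure.

The first (Theorem~\ref{th:main}) replaces the Hamming distance by a
transportation distance, in which moving a particle costs the distance
moved. It compares an arbitrary Lipschitz function with a single
vector-valued linear statistic. The Hamming distance is the case in which
the sites are mutually orthogonal, and there we recover~\eqref{eq:PP} up
to constants.

The second (Theorem~\ref{th:local}) concerns sums of local terms, such as
the spanning tree and exclusion functionals considered in~\cite{PP}. Here
the variance parameter is the variance of $f$ itself, and the Gaussian
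exponent has the correct constant.

Each theorem contains the logarithm of the ratio between the independent
scale and the true scale. This factor is bounded when the two are
comparable. We do not know whether it is needed otherwise; in dimension
one the variance bound holds without it (Proposition~\ref{pr:line}). We
do not address the question raised in~\cite{PP} about measures that are
only negatively associated.

Section~\ref{sec:SR} collects the facts we need. The results are stated
in Section~\ref{sec:results} and proved in Section~\ref{sec:proofs}.
Applications, including the proof of Theorem~\ref{th:gas}, are in
Section~\ref{sec:examples}, and Section~\ref{sec:dpp} treats point
processes.

\section{Strong Rayleigh measures and their covariances}\label{sec:SR}

A polynomial is \Em{stable} if it does not vanish when all its variables
lie in the open upper half plane. The law of $X\in\{0,1\}^n$ is
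\Em{strong Rayleigh} if $g(x):=\E\prod_ix_i^{X_i}$ is stable. Write
$p_i:=\E X_i$. We use the following results of Borcea, Br\"and\'en and
Liggett~\cite[Sections 3--5]{BBL}; for~(b)
see~\cite[Section~2]{PP}.

\begin{itemize}
\item[(a)] A strong Rayleigh measure is negatively associated, and it
remains strong Rayleigh when some coordinates are conditioned on.
\item[(b)] (Stochastic covering.) If $0<p_\ell<1$, the laws of the other
coordinates given $X_\ell=1$ and given $X_\ell=0$ can be coupled so that
the second configuration equals the first or exceeds it in exactly one
coordinate.
\item[(c)] $g(x)\neq0$ whenever $\Re x_i>0$ for all $i$. Indeed the
homogenization of $g$ is stable, and the variables of a homogeneous
polynomial may be rotated together.
\item[(d)] If $A_0,\dots,A_m$ are positive semidefinite, then
$\det(A_0+\sum_cx_cA_c)$ is stable or identically zero. A random vector in
$\{0,\dots,r\}^m$ with stable generating polynomial has the law of the
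row sums of a strong Rayleigh array in $\{0,1\}^{m\times r}$.
\item[(e)] Hermitian determinantal measures, spanning tree measures, and
symmetric exclusion processes with deterministic initial state are strong
Rayleigh.
\end{itemize}

Fix vectors $\phi_1,\dots,\phi_n$ in a real Hilbert space $\HH$, thought
of as the positions of the sites. Let $e_i$ be the standard basis of
$\R^n$. Set $\phi_0:=0$ and $e_0:=0$, so that the index $0$ represents a
reservoir at the origin.

\begin{defn}
A real function $f$ on the support of $X$ is \Em{$\phi$-Lipschitz} if
$|f(x)-f(y)|\le|\phi_i-\phi_j|$ whenever $x,y$ are in the support and
$x-y=e_i-e_j$ with $0\le i,j\le n$.
\end{defn}

Let $Y:=\sum_i\phi_iX_i$ and $\Var Y:=\E|Y-\E Y|^2$. For distinct
$i,j\ge1$ put
$$w_{ij}:=-\Cov(X_i,X_j),\qquad
w_{i0}=w_{0i}:=\Var X_i-\sum_{j\ge1,\ j\neq i}w_{ij}.$$
Let $b_\ell(f):=\E(f\mid X_\ell=1)-\E(f\mid X_\ell=0)$, with
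$b_\ell(f):=0$ if $X_\ell$ is deterministic.

\begin{lem}\label{lem:cov}
Let $X$ be strong Rayleigh. Then all $w_{ij}$ are nonnegative and
\begin{equation}\label{eq:lap}
\Var Y=\sum_{0\le i<j\le n}w_{ij}|\phi_i-\phi_j|^2
\le2\sum_i|\phi_i|^2\Var X_i .
\end{equation}
If $f$ is $\phi$-Lipschitz, then $|b_\ell(f)|\le2\max_i|\phi_i|$ and
\begin{equation}\label{eq:level1}
\sum_\ell b_\ell(f)^2\Var X_\ell\le2\Var Y .
\end{equation}
\end{lem}

\begin{proof}
Suppose $0<p_\ell<1$. By~(b), the two conditional laws can be realized as
$X'$ and $X'-e_\ell+e_J$, where $J\in\{0,\dots,n\}\setminus\{\ell\}$ is
random. Taking expectations of the $j$-th coordinate gives
$\P(J=j)=w_{\ell j}/\Var X_\ell$ for $j\ge1$, and hence also for $j=0$.
So the weights are nonnegative. Expanding the square gives the identity
in~\eqref{eq:lap}, and $|\phi_i-\phi_j|^2\le2|\phi_i|^2+2|\phi_j|^2$
gives the inequality. The coupling also shows that
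\begin{equation}\label{eq:b}
|b_\ell(f)|\le\E|\phi_\ell-\phi_J| .
\end{equation}
By Jensen's inequality,
$b_\ell(f)^2\Var X_\ell\le\sum_jw_{\ell j}|\phi_\ell-\phi_j|^2$.
Now sum over $\ell$.
\end{proof}

\section{Results}\label{sec:results}

\begin{thm}[comparison with a linear statistic]\label{th:main}
Let $X$ be strong Rayleigh and let $f$ be $\phi$-Lipschitz. Suppose
$$\Var Y\le V,\qquad\sum_i|\phi_i|^2\Var X_i\le S,\qquad
\max_i|\phi_i|\le D,$$
where $0<V\le2S$, and set $L:=1+\log(2S/V)$. Then
\begin{equation}\label{eq:var}
\Var f\le2VL,
\end{equation}
and for every $a>0$,
\begin{equation}\label{eq:tail}
\P(f-\E f\ge a)\le\exp\left(-\frac{a^2}{200\,VL+2600\,aD\sqrt L}\right).
\end{equation}
\end{thm}

\begin{unremarks}
$(i)$ The theorem applies equally to $-f$.

$(ii)$ Taking $S$ as small as possible, it is the variance that $Y$ would
have under independence. Always $VL\le2S$.

$(iii)$ A function that is Lipschitz-1 for the Hamming distance is
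$\phi$-Lipschitz when the $\phi_i$ are orthogonal of length $\sqrt2$. Then
one may take $V=S=2\sum_i\Var X_i$. This gives~\eqref{eq:PP}, up to
constants, with $\mu$ replaced by $\sum_ip_i(1-p_i)$.

$(iv)$ If $\HH=\R^d$, each coordinate of $Y$ is $\phi$-Lipschitz and one
of them has variance at least $d^{-1}\Var Y$. So~\eqref{eq:var} with
$V=\Var Y$ is optimal up to the factor $2dL$, for every measure.
\end{unremarks}

On the line there is no loss at all. The next statement resembles
Newman's covariance inequality for positively associated
variables~\cite{New}.

\begin{pr}\label{pr:line}
If $X$ is strong Rayleigh, $\HH=\R$ and $f$ is $\phi$-Lipschitz, then
$\Var f\le\Var Y$.
\end{pr}

We turn to local functionals. Say that $f:\{0,1\}^n\to\R$ is
\Em{$(M,\Delta)$-local} if $f=f_1+\dots+f_m$, where
\begin{itemize}
\item $f_t$ is Lipschitz-1 for the Hamming distance and depends only on
the coordinates in a block $B_t$;
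\item $\E\sum_{i\in B_t}X_i\le M$ for every $t$;
\item each coordinate lies in at most $\Delta$ blocks, where $\Delta\ge1$.
\end{itemize}
A block may be arbitrarily large and may meet arbitrarily many other
blocks. Write $\kappa_r$ for the $r$-th cumulant and $\Phi$ for the
standard normal distribution function.

\begin{thm}[exact variance for local functionals]\label{th:local}
Let $X$ be strong Rayleigh with $\mu=\E\sum_iX_i$, and let $f$ be
$(M,\Delta)$-local. Then
$$\E e^{zf}\neq0\qquad\text{for all complex $z$ with }
|z|\le\rho:=e^{-100(M+\Delta)}.$$
Suppose $\sigma^2:=\Var f>0$ and let $L_f:=\log(e+\mu/\sigma^2)$. There
is a constant $C$, depending only on $M$ and $\Delta$, such that
\begin{align}
|\kappa_r(f)|&\le r!\,\sigma^2\,(CL_f)^{r-2}\qquad(r\ge3),
\label{eq:cum}\\
\P(f-\E f\ge a)&\le\exp\left(-\frac{a^2}{2\sigma^2+CL_f\,a}\right)
\qquad(a>0),\label{eq:bern}\\
\sup_s\big|\P(f-\E f\le s\sigma)-\Phi(s)\big|&\le CL_f/\sigma .
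\label{eq:BE}
\end{align}
\end{thm}

Thus local functionals are asymptotically normal as soon as
$\sigma/\log(e+\mu)\to\infty$. When $\sigma^2$ is of order $\mu$, the rate
in~\eqref{eq:BE} is the classical $\mu^{-1/2}$.

\subsection*{Continuous version}

Let $\ZZ$ be a determinantal point process on a standard Borel space
$\Xi$, with Hermitian kernel $K$ relative to a measure $\nu$, and with
finite expected number of points. Let $\phi$ be a measurable map from
$\Xi$ to a separable Hilbert space, and set $Y:=\int\phi\,d\ZZ$. A
measurable function $f$ on finite counting measures is $\phi$-Lipschitz if
$$|f(\xi+\delta_x)-f(\xi+\delta_y)|\le|\phi(x)-\phi(y)|,\qquad
|f(\xi+\delta_x)-f(\xi)|\le|\phi(x)| .$$
If $\ZZ$ has exactly $N$ points, $f$ need only be defined on measures of
mass $N$, and the second condition is dropped.

\begin{thm}\label{th:cont}
Let $f$ be $\phi$-Lipschitz. Suppose that $|\phi|\le D$, $\Var Y\le V$ and
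$\int|\phi(x)|^2K(x,x)\,d\nu(x)\le S$, where $0<V\le2S$. Then $f(\ZZ)$
satisfies~\eqref{eq:var} and~\eqref{eq:tail}.
\end{thm}

\section{Proofs}\label{sec:proofs}

\subsection{From zero-free regions to cumulants}

Both main theorems use the next lemma. Its reflection argument is due to
Michelen and Sahasrabudhe~\cite{MS}. The last step is the classical
coefficient bound for typically real functions.

\begin{lem}\label{lem:strip}
Let $Z$ be a bounded real random variable with variance $\sigma^2>0$, and
let $R\ge2\ee>0$. Suppose $\Psi(z):=\log\E e^{zZ}$ extends analytically to
a neighborhood of the rectangle $|\Re z|\le R$, $|\Im z|\le2\ee$, with
$|\Psi'|\le A$ on the rectangle. If
\begin{equation}\label{eq:cond}
8A\,e^{-\pi R/(8\ee)}\le R\sigma^2,
\end{equation}
then $|\kappa_r(Z)|\le2\,r!\,\sigma^2\ee^{2-r}$ for all $r\ge3$.
\end{lem}

\begin{proof}
Let $u(x,y):=\Re\Psi(x+iy)=\log|\E e^{(x+iy)Z}|$, so that
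$u(x,y)\le u(x,0)$. Fix $0<b\le\ee$. On $[-R,R]\times[0,b]$ consider the
harmonic function
$$v(x,y):=u(x,y)-u(x,2b-y)+2Ab\cos\Big(\frac{\pi y}{2b}\Big)
\frac{\cosh(\pi x/2b)}{\cosh(\pi R/2b)} .$$
It vanishes on $y=b$ and is nonnegative on $y=0$. It is nonnegative on
$x=\pm R$ as well, because $|u(x,y)-u(x,2b-y)|\le2A(b-y)$ and
$\cos(\pi y/2b)\ge1-y/b$. Hence $v\ge0$ throughout. Divide by $b-y$ and
let $y\uparrow b$. For $|x|\le\ee\le R/2$ this gives
$$\Im\Psi'(x+ib)\ge-\pi A\,e^{-\pi R/(4b)}
\ge-\pi A\cdot\frac{8b}{\pi R}\,e^{-\pi R/(8\ee)}\ge-\sigma^2b .$$
Therefore $F(z):=\Psi'(z)-\Psi'(0)+\sigma^2z=\sum_{k\ge1}a_kz^k$ has
nonnegative imaginary part on the upper half of the disc $|z|\le\ee$. Its
coefficients are real, so
$$a_k\ee^k=\frac2\pi\int_0^\pi\Im F(\ee e^{i\theta})\sin k\theta\,d\theta.$$
Since $|\sin k\theta|\le k\sin\theta$ on $[0,\pi]$, we get
$|a_k|\ee^k\le ka_1\ee$. Finally, $a_1=2\sigma^2$ and
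$a_{r-1}=\kappa_r(Z)/(r-1)!$ for $r\ge3$.
\end{proof}

For linear statistics this gives a two-sided estimate. The lower bound is
what we shall need most.

\begin{cor}\label{cor:linear}
Let $X$ be strong Rayleigh and let $h=\sum_ic_iX_i$ with $c_i\in[-1,1]$.
For real $|\lambda|\le1/27$,
$$\tfrac14\lambda^2\Var h\le\log\E e^{\lambda(h-\E h)}
\le\tfrac34\lambda^2\Var h .$$
\end{cor}

\begin{proof}
We may assume $\Var h>0$. Put $x_j=e^{zc_j}$, so that $\E e^{zh}=g(x)$.
By~(c), this does not vanish for $|\Im z|<\pi/2$. As a function of $x_j$
alone, $g$ is affine with no zero in the open right half plane. Hence for
$|\Im z|\le\pi/4$,
$$|x_j\partial_jg/g|\le|x_j|/\Re x_j\le\sqrt2,$$
and so $|\Psi'|\le\sqrt2\,n$ on this strip. Lemma~\ref{lem:strip} applies
with $\ee=\pi/8>1/3$ and $R$ large. The terms of order at least three in
the cumulant series thus contribute at most
$2\lambda^2\Var h\sum_{k\ge1}(3|\lambda|)^k\le\frac14\lambda^2\Var h$ in
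absolute value.
\end{proof}

\subsection{Conditional variances}

Conditioning reduces the variance of $Y$ on average. We need this to
hold also at the level of exponential moments.

\begin{lem}\label{lem:condvar}
Let $X$ be strong Rayleigh and $\max_i|\phi_i|\le1$. Let $\G$ be generated
by a random set of coordinates, independent of $X$, together with the
values of $X$ on that set. Then for $0\le s\le10^{-5}$,
$$\log\E\exp\big(s\Var(Y\mid\G)\big)\le8s\Var Y .$$
\end{lem}

\begin{proof}
First let $h=\sum_ic_iX_i$ with $|c_i|\le1$. Let $0\le s\le54^{-2}$ and
$\lambda:=2\sqrt s$. The law of $X$ given $\G$ is strong Rayleigh, so the
lower bound in Corollary~\ref{cor:linear}, at $\lambda$ and at $-\lambda$,
gives
$$\exp\big(s\Var(h\mid\G)\big)\le
\E(e^{\lambda h}\mid\G)^{1/2}\,\E(e^{-\lambda h}\mid\G)^{1/2}.$$
By Cauchy--Schwarz and the upper bound in the same corollary,
\begin{equation}\label{eq:scalar}
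\log\E\exp\big(s\Var(h\mid\G)\big)\le3s\Var h .
\end{equation}

To pass to vectors we use Schoenberg's random Fourier representation. Let
$\gamma$ be a standard Gaussian vector in the span of the $\phi_i$, and
let $\theta$ be independent and uniform on $[0,2\pi]$. Put
$$c_i:=\tfrac12\big(\sin(\langle\gamma,\phi_i\rangle+\theta)-\sin\theta\big),
\qquad h_c:=\sum_ic_iX_i .$$
Then $|c_i|\le1$ and $c_0=0$. Write $\E_c$ for the average over
$(\gamma,\theta)$. With $d:=|\phi_i-\phi_j|\le2$,
$$\E_c(c_i-c_j)^2=\tfrac14\big(1-e^{-d^2/2}\big)\in[d^2/20,\ d^2/8].$$
The weights in~\eqref{eq:lap} are nonnegative, both for the law of $X$ and
for its conditional law. Therefore
$$\Var(Y\mid\G)\le20\,\E_c\Var(h_c\mid\G),\qquad
\E_c\Var h_c\le\tfrac18\Var Y .$$
H\"older's inequality and~\eqref{eq:scalar} now give
$$\log\E e^{s\Var(Y\mid\G)}\le
\E_c\log\E e^{20s\Var(h_c\mid\G)}\le\tfrac{60}{8}\,s\Var Y .\qedhere$$
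\end{proof}

\subsection{Proof of Theorem~\ref{th:main} and Proposition~\ref{pr:line}}

We reveal the coordinates in random order, as in the localization schemes
of~\cite{CE}. A logarithm enters in a similar way in the matrix martingale
of Kyng and Song~\cite{KS}. By scaling we may assume $D=1$.

Let $\tau_1,\dots,\tau_n$ be independent mean one exponential variables,
independent of $X$. Reveal $X_\ell$ at time $\tau_\ell$, and let $\F_t$ be
the information available at time $t$. The revealed data form a Markov
chain with finitely many states, and the law of $X$ given $\F_t$ is strong
Rayleigh. Let $p_\ell(t)$ and $b_\ell(t)$ denote $p_\ell$ and $b_\ell(f)$
computed under this law, and put
$$V_t:=\Var(Y\mid\F_t),\qquad
S_t:=\sum_\ell|\phi_\ell|^2\Var(X_\ell\mid\F_t),\qquad
I:=\int_0^\infty V_t\,dt .$$

The martingale $\E(f\mid\F_t)$ is constant between the times $\tau_\ell$.
Each unrevealed coordinate $\ell$ is revealed at rate one, and causes a
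jump of $(X_\ell-p_\ell(t-))\,b_\ell(t-)$. By Lemma~\ref{lem:cov}, the
jumps are at most $2$ in absolute value, and the predictable quadratic
variation grows at rate
\begin{equation}\label{eq:rate}
\sum_\ell b_\ell(t)^2\Var(X_\ell\mid\F_t)\le2V_t .
\end{equation}

\medskip\noindent{\em The variance.}
We have $\E V_t\le V$. Also $V_t\le2S_t$ by~\eqref{eq:lap}, and
$\E S_t\le e^{-t}S$, because revealed coordinates contribute nothing to
$S_t$. Hence
$$\Var f\le2\,\E I\le2\int_0^\infty\min(V,2Se^{-t})\,dt=2VL .$$

\medskip\noindent{\em Exponential moments of $I$.}
Split $I=I_1+I_2$ at time $L$. By H\"older's inequality and
Lemma~\ref{lem:condvar}, for $0\le sL\le10^{-5}$,
\begin{equation}\label{eq:I1}
\log\E e^{sI_1}\le\frac1L\int_0^L\log\E e^{sLV_t}\,dt\le8sLV .
\end{equation}

For $I_2$ we use a standard fact about Markov chains. If $Z_t$ is a sum of
jumps, a jump of size $u$ occurring at rate $q_t(u)$, then
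\begin{equation}\label{eq:expmart}
\E\exp\Big(Z_\infty-\int_0^\infty\sum_uq_t(u)(e^u-1)\,dt\Big)\le1 .
\end{equation}
Let $\xi_\ell:=X_\ell$ if $p_\ell\le1/2$ and $\xi_\ell:=1-X_\ell$
otherwise, so that $\E\xi_\ell\le2\Var X_\ell$. Define
$$Q:=\sum_\ell|\phi_\ell|^2\xi_\ell\one_{\tau_\ell>L},\qquad
\Gamma:=\int_L^\infty\sum_\ell|\phi_\ell|^2\one_{\tau_\ell>t}\,
\E(\xi_\ell\mid\F_t)\,dt .$$
Then $I_2\le2\int_L^\infty S_t\,dt\le2\Gamma$. Let $0\le\theta\le1/2$.
Apply~\eqref{eq:expmart} with $Z_\infty=-\theta Q$, using $1-e^{-u}\ge u/2$
on $[0,1]$. This gives $\E e^{\theta\Gamma/2-\theta Q}\le1$, and so by
Cauchy--Schwarz
$$\E e^{\theta\Gamma/4}\le(\E e^{\theta Q})^{1/2}.$$
Write $Q=Q^++Q^-$ according to the two cases in the definition of
$\xi_\ell$. Average over the $\tau_\ell$ and use negative association
within each group. With the product running over the corresponding group,
$$\E e^{2\theta Q^\pm}\le\prod_\ell
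\Big(1+e^{-L}(e^{2\theta|\phi_\ell|^2}-1)\,\E\xi_\ell\Big).$$
Since $e^u-1\le2u$ on $[0,1]$, another use of Cauchy--Schwarz gives
$\E e^{\theta Q}\le\exp(4\theta Se^{-L})\le e^{\theta V}$. Taking
$\theta=8s$, we find $\log\E e^{sI_2}\le4sV$ for $0\le s\le1/16$. Together
with~\eqref{eq:I1} and Cauchy--Schwarz, this yields
\begin{equation}\label{eq:I}
\log\E e^{sI}\le12\,sLV\qquad\text{for }0\le2sL\le10^{-5}.
\end{equation}

\medskip\noindent{\em The tail.}
Apply~\eqref{eq:expmart} to $2\lambda(\E(f\mid\F_t)-\E f)$, where
$0\le\lambda\le1/4$. The jumps have mean zero and size at most one, and
$e^u-1-u\le u^2$ for $|u|\le1$. So~\eqref{eq:rate} gives
$$\E\exp\big(2\lambda(f-\E f)-8\lambda^2I\big)\le1 .$$
By Cauchy--Schwarz and~\eqref{eq:I},
$$\E e^{\lambda(f-\E f)}\le\big(\E e^{8\lambda^2I}\big)^{1/2}
\le e^{48\lambda^2VL}\qquad\text{for }0\le\lambda\le\frac1{1300\sqrt L}.$$
Choose $\lambda:=\min\{a/(96VL),\,1/(1300\sqrt L)\}$. Markov's inequality
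gives $\P(f-\E f\ge a)\le e^{-\lambda a/2}$, which
implies~\eqref{eq:tail}. \qed

\begin{proof}[Proof of Proposition~\ref{pr:line}]
Reveal the coordinates in a fixed order: first those with $\phi_i\ge0$, in
decreasing order of $\phi_i$, and then the others, in increasing order.
When $\ell$ is revealed, its partner $J$ in the proof of
Lemma~\ref{lem:cov} is either $0$ or unrevealed. Hence $\phi_\ell-\phi_J$
has constant sign. By~\eqref{eq:b}, under the current conditional law,
$$|b_\ell(f)|\le|\E(\phi_\ell-\phi_J)|=|b_\ell(Y)| .$$
Each increment of the martingale of $f$ is therefore no larger in absolute
value than the corresponding increment for $Y$. Sum the second moments.
\end{proof}

\subsection{Proof of Theorem~\ref{th:local}}

We insert the factors $e^{zf_t}$ into the generating polynomial one at a
time, in the spirit of the Asano--Ruelle contraction method~\cite{Rue}. We
keep track of the marginals of the resulting complex measure and of its
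conditionings. The difficulty is that one block can affect the marginals
of all the other coordinates, so these must be kept from growing. Bounding
a total influence by means of a zero-free region, as we do
in~\eqref{eq:cara}, is an idea from~\cite{AASV}.

Discard the coordinates with $p_j=0$, identify configurations with subsets
of $[n]$, and fix $|z|\le\rho$. Let
$$G_t(x):=\E\Big[e^{z(f_1+\dots+f_t)(X)}\prod_ix_i^{X_i}\Big],\qquad
\partial_A:=\prod_{i\in A}\partial_i .$$
Call $A$ \Em{admissible} if $\P(A\subseteq X)>0$. If $A$ is not
admissible, then $\partial_AG_t\equiv0$. Let $d_j(t)\le\Delta$ be the
number of blocks among $B_1,\dots,B_t$ that contain $j$. Put
$$\DD_t:=\Big\{x\in\C^n:|x_j-1|\le\frac12-\frac{d_j(t)}{2\Delta}
\text{ for all }j\Big\},\qquad
\beta_j(t):=4p_j\Big(1+\frac1\Delta\Big)^{d_j(t)} .$$
Note that $\beta_j(t)\le11p_j$ and that $\one=(1,\dots,1)\in\DD_t$.

\begin{lem}\label{lem:induction}
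For $0\le t\le m$, every admissible $A$, every $j$ and every $x\in\DD_t$,
\begin{equation}\label{eq:inv}
|\partial_j\partial_AG_t(x)|<\beta_j(t)\,|\partial_AG_t(x)| .
\end{equation}
In particular $\partial_AG_t$ has no zeros in $\DD_t$.
\end{lem}

\begin{proof}
{\em The case $t=0$.} By~(a) and~(c), $\partial_Ag$ has no zeros in the
product of right half planes. It is affine in $x_j$, so
$\psi:=\partial_j\partial_Ag/\partial_Ag$ has nonnegative real part there.
Negative association gives $0\le\psi(\one)\le p_j$. For $x\in\DD_0$, the
function $s\mapsto\psi(\one+2s(x-\one))$ has nonnegative real part on the
unit disc and is real at $0$. Carath\'eodory's inequality at $s=1/2$ gives
$|\psi(x)|\le3p_j$.

\medskip\noindent{\em The effect of one factor.}
Assume~\eqref{eq:inv} for $t-1$. Write $B:=B_t$, $F:=e^{zf_t}$ and
$\beta_j:=\beta_j(t-1)$. For $T\subseteq B\setminus A$ let
$$c_{A,T}:=\sum_{U\subseteq T}(-1)^{|T\setminus U|}\frac{F(A\cup U)}{F(A)}.$$
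By M\"obius inversion,
$F(\omega)=F(A)\sum_{T\subseteq(\omega\cap B)\setminus A}c_{A,T}$ for all
$\omega\supseteq A$. Hence, for every set $A$,
\begin{equation}\label{eq:op}
\partial_AG_t=F(A)\,(1+\T_A)\,\partial_AG_{t-1},\qquad
\T_A:=\sum_{\emptyset\neq T\subseteq B\setminus A}c_{A,T}\,
\Big(\prod_{i\in T}x_i\Big)\partial_T .
\end{equation}
Since $f_t$ is Lipschitz-1, for $T\neq\emptyset$ we have
$$|c_{A,T}|\le2^{|T|}(e^{|z||T|}-1)\le|z|(2e)^{|T|}.$$

Suppose that a multi-affine polynomial $P$ satisfies, at some
$x\in\DD_0$,
\begin{equation}\label{eq:Lambda}
\sum_{i\in B}|\partial_i\partial_TP|\le\Lambda\,|\partial_TP|\qquad
\text{for all }T\subseteq B .
\end{equation}
Then by induction on $k$,
$\sum_{T\subseteq B,\,|T|=k}|\partial_TP|\le\Lambda^k|P|/k!$. Since
$|x_i|\le3/2$ and $3e<9$, it follows that
\begin{equation}\label{eq:small}
|\T_AP|\le|z|\,(e^{9\Lambda}-1)\,|P|\qquad\text{at }x .
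\end{equation}
Set $\eta:=\rho\,e^{9(11M+4\Delta)}$, so that
$|z|\le\eta\le1/(8\Delta)$. By the induction hypothesis, each
$\partial_AG_{t-1}$ satisfies~\eqref{eq:Lambda} on $\DD_{t-1}$ with
$\Lambda=11\sum_{i\in B}p_i\le11M$. Thus~\eqref{eq:op}
and~\eqref{eq:small} give, for every $A$,
\begin{equation}\label{eq:ratio}
\big|\partial_AG_t-F(A)\,\partial_AG_{t-1}\big|
\le\eta\,\big|F(A)\,\partial_AG_{t-1}\big|\qquad\text{on }\DD_{t-1}.
\end{equation}

Now fix an admissible $A$ and a point $x\in\DD_t$, and let
$H:=\partial_AG_{t-1}$. By~\eqref{eq:ratio}, $\partial_AG_t(x)\neq0$. This
proves~\eqref{eq:inv} for $j\in A$, where the left side is zero.

\medskip\noindent{\em Coordinates inside the block.}
If $j\in B\setminus A$, apply~\eqref{eq:ratio} to $A$ and to $A\cup\{j\}$.
This gives
$$\Big|\frac{\partial_j\partial_AG_t}{\partial_AG_t}\Big|
<e^{|z|}\,\frac{1+\eta}{1-\eta}\,\beta_j\le e^{4\eta}\beta_j
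\le\Big(1+\frac1\Delta\Big)\beta_j=\beta_j(t).$$

\medskip\noindent{\em Coordinates outside the block.}
If $j\notin A\cup B$, we must show that the bound does not increase at all.
For $|\zeta|\le1/\beta_j$ let $P:=H+\zeta\,\partial_jH$. We claim that $P$
satisfies~\eqref{eq:Lambda} at $x$ with $\Lambda=11M+4\Delta$.

Let $T\subseteq B$. If $\partial_TH\equiv0$, then $\partial_TP\equiv0$ and
there is nothing to prove. Otherwise $T$ is disjoint from $A$, the set
$A\cup T$ is admissible, and
$$\partial_TP=q\,\partial_TH,\qquad
q:=1+\zeta\,\frac{\partial_j\partial_TH}{\partial_TH}.$$
By the induction hypothesis, $\Re q>0$ on $\DD_{t-1}$. Let $u\in\C^n$ have
entries of modulus one on $B$ and vanish elsewhere. Then
$x+su/(2\Delta)\in\DD_{t-1}$ for $|s|\le1$. A function $k(s)$ with
positive real part on the unit disc satisfies $|k'(0)|\le2\Re k(0)$.
Choosing the phases of $u$ suitably, we obtain
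\begin{equation}\label{eq:cara}
\sum_{i\in B}|\partial_iq(x)|\le4\Delta\,|q(x)| .
\end{equation}
The claim follows from~\eqref{eq:cara} and the product rule.

Taking $T=\emptyset$ above shows $P(x)\neq0$, so by~\eqref{eq:small} we
have $(1+\T_A)P\neq0$ at $x$. Since $j\notin B$, we have
$F(A\cup\{j\})=F(A)$ and $\T_{A\cup\{j\}}=\T_A$. So~\eqref{eq:op} shows
that
$$\partial_AG_t(x)+\zeta\,\partial_j\partial_AG_t(x)\neq0\qquad
\text{for all }|\zeta|\le1/\beta_j .$$
This is~\eqref{eq:inv}, with $\beta_j(t)=\beta_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:local}]
Lemma~\ref{lem:induction} gives $\E e^{zf}=G_m(\one)\neq0$. For the
remaining assertions we may subtract constants so that
$f_t(\emptyset)=0$ for every $t$. Let $m_t:=\sum_{i\in B_t}p_i\le M$.
By~\eqref{eq:op} and~\eqref{eq:small} with $\Lambda=11m_t$,
$$\Big|\frac{G_t(\one)}{G_{t-1}(\one)}-1\Big|\le\rho\,(e^{99m_t}-1)
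\le\tfrac12\min(m_t,1).$$
Summing principal logarithms, we see that $\Psi(z)=\log\E e^{zf}$ is
analytic on the disc $|z|\le\rho$, with $|\Psi|\le\sum_tm_t\le\Delta\mu$.

Apply Lemma~\ref{lem:strip} with $R=\rho/2$ and $\ee\le\rho/8$. By
Cauchy's estimate we may take $A=3\Delta\mu/\rho$.
Condition~\eqref{eq:cond} becomes
$$e^{\pi\rho/(16\ee)}\ge\frac{48\Delta\mu}{\rho^2\sigma^2},$$
which holds for $1/\ee=C_0L_f$ with a suitable $C_0=C_0(M,\Delta)$. Thus
$|\kappa_r(f)|\le2\,r!\,\sigma^2\ee^{2-r}$ for $r\ge3$,
proving~\eqref{eq:cum}.

Summing the cumulant series gives
$$\log\E e^{\lambda(f-\E f)}\le
\frac{\lambda^2\sigma^2}{2(1-4\lambda/\ee)}\qquad
\text{for }0\le\lambda<\ee/4 .$$
The choice $\lambda=a/(\sigma^2+4a/\ee)$ in Markov's inequality
proves~\eqref{eq:bern}.

Finally, a standardized variable whose cumulants satisfy
$|\kappa_r|\le r!\,\delta^{r-2}$ for all $r\ge3$ is within $O(\delta)$ of
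the standard normal in Kolmogorov distance~\cite[Corollary~2.1]{SS}. With
$\delta=CL_f/\sigma$ this gives~\eqref{eq:BE}.
\end{proof}

\section{Applications}\label{sec:examples}

\subsection{Projection processes}

Let $K$ be an orthogonal projection of finite rank on $L^2(\nu)$. The
two-point function of the associated determinantal process gives the
standard formulas
\begin{equation}\label{eq:proj}
\Var Y=\frac12\iint|\phi(x)-\phi(y)|^2|K(x,y)|^2\,d\nu(x)\,d\nu(y)
=\sum_k\|(1-K)\,\phi^{(k)}K\|_{\rm HS}^2 .
\end{equation}
Here the $\phi^{(k)}$ are the real or complex coordinates of $\phi$,
acting by multiplication. So the parameter $V$ is easy to compute.

In Theorem~\ref{th:gas} the conditional variances are bounded
deterministically. This makes Lemma~\ref{lem:condvar} unnecessary and
gives better constants than Theorem~\ref{th:cont}.

\begin{proof}[Proof of Theorem~\ref{th:gas}]
Suppose first that $\nu$ has finite support. The set of occupied atoms is
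determinantal, with $K$ the projection onto the polynomials of degree less
than $N$. Take $\phi(z)=z$, so that $f$ is $\phi$-Lipschitz. The operator
$(1-K)zK$ has norm at most one. It annihilates the polynomials of degree
less than $N-1$, so its rank is at most one. By~\eqref{eq:proj},
$\Var Y\le1$, whatever $\nu$ and $N$ may be.

Now reveal $z_1,z_2,\dots$ in turn, as in~\cite{PP}. When $r$ points
remain, they form an ensemble of the same type, with background measure
$\prod_{i\le N-r}|z-z_i|^2\,\nu(dz)$. Compute $p_\ell$ and $b_\ell(f)$ in
this ensemble. The next point is the atom $\ell$ with probability
$p_\ell/r$, and the conditional expectation of $f$ then changes by
$(1-p_\ell)\,b_\ell(f)$. By Lemma~\ref{lem:cov}, this increment is at most
$2$ in absolute value, and its conditional variance is at most
$$\frac1r\sum_\ell p_\ell(1-p_\ell)\,b_\ell(f)^2\le\frac2r .$$
Hence $\Var f\le2H_N$. Freedman's inequality~\cite{Fre} states that a
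martingale with increments at most $b$ and total conditional variance at
most $v$ gains $a$ or more with probability at most
$\exp(-a^2/(2v+2ab/3))$. Take $b=2$ and $v=2H_N$.

A general $\nu$ is a weak limit of finitely supported measures. The
corresponding $N$-point laws converge weakly and $f$ is bounded and
continuous, so both bounds pass to the limit.
\end{proof}

\begin{example}[spherical ensemble]
This process has $N$ points on the unit sphere in $\R^3$. Relative to
normalized area, $|K(x,y)|^2=N^2(1-|x-y|^2/4)^{N-1}$; see~\cite{Kri}.
Take $\phi(x)=x$. For fixed $x$, the variable $|x-y|^2/4$ is uniform on
$[0,1]$, so~\eqref{eq:proj} gives $\Var Y=2N/(N+1)$.
Theorem~\ref{th:cont} applies with $V=2$, $S=N$ and $D=1$. Every
symmetric function that is Lipschitz-1 in each point, for the chordal
distance, has variance at most $4(1+\log N)$, and exponential tails on the
scale $\sqrt{1+\log N}$.
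\end{example}

\begin{example}[determinantal Monte Carlo]
Let $\nu$ be a finite measure on the unit ball of $\R^d$ whose support has
nonempty interior. Let $K$ project onto the polynomials of total degree at
most $q$, so that $N=\binom{q+d}{d}$. Processes of this kind are used for
quadrature in~\cite{BH}. The operators $(1-K)x_kK$ annihilate the
polynomials of degree less than $q$, and $\sum_kx_k^2\le1$.
So~\eqref{eq:proj} gives
$$\Var Y\le\binom{q+d-1}{d-1}=\frac{dN}{q+d}.$$
Let $\mathcal A$ be any class of Lipschitz-1 functions on the ball, and
consider the worst quadrature error
$$f:=\sup_{\psi\in\mathcal A}\Big|\sum_i\psi(x_i)-\E\sum_i\psi(x_i)\Big| .$$
By Theorem~\ref{th:cont}, $f$ concentrates about its mean on the scale
$N^{1/2-1/(2d)}\sqrt{\log N}$, with a constant that depends only on $d$.
The size of $\mathcal A$ plays no role.
\end{example}

\subsection{Exclusion measures and spanning trees}

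\begin{example}[symmetric exclusion]
Run the symmetric exclusion process with arbitrary rates on a graph with
$n$ vertices and maximum degree $\Delta$, from any deterministic state. Let
$f$ count the edges with exactly one occupied endpoint at time $t$. This is
a $(2,\Delta)$-local function of a strong Rayleigh measure. For the torus
with one half initially filled, \cite{PP} gives a bound with variance
parameter of order $n$, which is informative about the fluctuations only
once the particles have spread over the torus. Theorem~\ref{th:local}
gives, at every time and on every graph,
$$\P(|f-\E f|\ge a)\le2\exp\left(-\frac{a^2}
{2\sigma_t^2+Ca\log(e+n/\sigma_t^2)}\right),$$
where $\sigma_t^2:=\Var f>0$ and $C=C(\Delta)$. It also gives asymptotic
normality whenever $\sigma_t/\log n\to\infty$.
\end{example}

\begin{example}[spanning trees]
Let $f$ be the number of vertices of odd degree in a weighted random
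spanning tree. Take the blocks to be the sets of edges at each vertex. Then
$f$ is $(M,2)$-local, where $M$ is the largest expected degree in the tree.
For the uniform spanning tree of a vertex-transitive graph, $M<2$.
So~\eqref{eq:bern} holds with an absolute constant on all such graphs,
however large their degrees.
\end{example}

\section{Determinantal point processes}\label{sec:dpp}

It remains to deduce the continuous version from the discrete one.

\begin{proof}[Proof of Theorem~\ref{th:cont}]
Suppose first that $K$ has finite rank $r$. Choose points $x_1,x_2,\dots$
of $\Xi$ whose images under $\phi$ are dense in $\phi(\Xi)$. Let
$\pi_m(x)$ be the first of $x_1,\dots,x_m$ whose image is nearest to
$\phi(x)$, and let $\ZZ_m$ be the image of $\ZZ$ under $\pi_m$. The
numbers of points of $\ZZ$ in the cells $\Xi_c:=\pi_m^{-1}(x_c)$ have
generating polynomial
$$\det\Big(1-K+\sum_{c\le m}y_c\,K^{1/2}\one_{\Xi_c}K^{1/2}\Big),$$
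the determinant being taken on the range of $K$. By~(d), this polynomial
is stable, and the counts are the row sums of a strong Rayleigh array.

Give every site in row $c$ the position $\phi(x_c)$. Then $f(\ZZ_m)$ is a
$\phi$-Lipschitz function of the array, and its linear statistic is
$Y_m:=\int\phi\,d\ZZ_m$. Moreover, the sum over the array satisfies
$$\sum_i|\phi_i|^2\Var X_i\le\int|\phi(\pi_mx)|^2K(x,x)\,d\nu(x).$$
Both $|f(\ZZ_m)-f(\ZZ)|$ and $|Y_m-Y|$ are at most
$\int|\phi\circ\pi_m-\phi|\,d\ZZ$. This tends to zero and is bounded by
$2Dr$. So for each $\delta>0$ and all large $m$, Theorem~\ref{th:main}
applies with parameters $V+\delta$, $S+\delta$ and $D$. Let $m\to\infty$
and then $\delta\to0$.

In general, $K$ has eigenvalues $\lambda_k\in[0,1]$ with finite sum. The
process $\ZZ$ is obtained by keeping the $k$-th eigenfunction with
probability $\lambda_k$, independently, and sampling the projection
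process of the span of those kept~\cite[Theorem~7]{HKPV}. Let $\ZZ^{(r)}$
be the process built from the first $r$ eigenfunctions only, and let $N$ be
the total number of eigenfunctions kept. We can couple so that
$\ZZ^{(r)}=\ZZ$ with probability at least $1-\sum_{k>r}\lambda_k$, and so
that both processes have at most $N$ points. The variable $N$ has all
moments, and $|f(\xi)-f(0)|$ and $|\int\phi\,d\xi|$ are at most
$D\,\xi(\Xi)$. Hence $f(\ZZ^{(r)})\to f(\ZZ)$ and
$\int\phi\,d\ZZ^{(r)}\to Y$ in $L^2$. The intensity of $\ZZ^{(r)}$ is at
most that of $\ZZ$, so the bounds pass to the limit as before. If the
number of points is deterministic, then $K$ has finite rank and this step
is not needed.
\end{proof}

\end{document}
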